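\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\En}{\mathcal E}
\newcommand{\va}{\mathbf a}
\newcommand{\vb}{\mathbf b}
\newcommand{\vl}{\mathbf l}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Nonlinear Stark-Wannier delocalization]{Delocalization in the discrete nonlinear Stark-Wannier equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the one-dimensional discrete Schr\"odinger equation with a cubic nonlinearity and a constant external field. In the linear equation all the moments of a localized wave packet stay bounded. We prove that, when the field is strong compared with the hopping, any nonzero nonlinearity destroys this property: there are arbitrarily small, rapidly decreasing initial data whose moments of every order $p>1$ are unbounded in time. The mass is transported by Arnold diffusion.

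\bigskip

{\it AMS classification (MSC 2020):} 35Q55, 37K60, 37J40.
\end{abstract}

\maketitle

\section{Introduction}

A constant force does not make a quantum particle drift along a lattice. In the one-band approximation the spectrum is a Stark-Wannier ladder, the eigenfunctions decay faster than exponentially, and wave packets perform Bloch oscillations. For a Bose-Einstein condensate in a tilted optical lattice the interaction between the atoms must be included, and the basic question is whether localization survives it.

The standard model is the \emph{discrete nonlinear Stark-Wannier equation}
\begin{equation}\label{eq}
i\dot u_n=-\beta(u_{n+1}+u_{n-1})+fnu_n+\nu|u_n|^2u_n,\qquad n\in\Z,
\end{equation}
with real parameters $\beta,f,\nu$. Sacchetti \cite{S} derived its stationary version from the Gross-Pitaevskii equation, for a field truncated at large distance, and found a cascade of localized stationary solutions. Here we study the time evolution, with the field not truncated. Spreading is measured by the moments
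\[
\mathcal M_p(u)=\sum_n|n|^p|u_n|^2 .
\]
If $\nu=0$ and the initial datum decreases rapidly, all of them are bounded in time. This property is called dynamical localization.

Numerical experiments \cite{KKF,KGK} indicate that wave packets spread when $\nu\neq0$. The rigorous results on related models mostly concern localization. Localized quasi-periodic solutions exist if a random potential is added to \eqref{eq} \cite{HS}, and finitely many interacting quantum particles have pure point spectrum \cite{DHLV}. Arnold diffusion \cite{A} has been proposed as a mechanism of delocalization in disordered chains \cite{Ba}, and it has been proved for lattices of pendula with specially designed couplings \cite{KLS,GG}. The problem is also the lattice counterpart of Bourgain's question on unbounded Sobolev norms \cite{Bo}, for which we refer to \cite{CKSTT,H,Ch}. To our knowledge no solution of \eqref{eq} with finite but unbounded moments was known.

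We prove that dynamical localization fails for every $\nu\neq0$, provided that $\beta/f$ is nonzero and small. Precisely (Theorem \ref{main}), there are arbitrarily small, rapidly decreasing initial data such that
\[
\limsup_{t\to+\infty}\mathcal M_p(u(t))=+\infty\qquad\mbox{for every }p>1 .
\]
In particular the mean square displacement is unbounded. These solutions are special. We obtain no rate of growth, and we make no claim about the subdiffusive laws observed numerically for typical data.

Conservation of energy keeps the centre of mass bounded, so a wave packet cannot travel as a whole. We let instead a long, almost empty chain of equidistant sites fill up. Its phases are locked to each other, so that it can be fed from one end. It is fed by eleven much heavier sites close to the origin. Three of them form a pendulum moving near its separatrix, and we choose the times of its turns so that mass is pumped in the right direction. The process ends on an exact periodic solution, and for this reason it can be repeated infinitely often on larger and larger scales. We construct it backwards in time.

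The analytical tools are classical: local normal forms on lattices \cite{BFG}, continuation of multi-site periodic solutions \cite{MA}, and the Melnikov integral. The idea of producing a drift by switching between hyperbolic motions is taken from \cite{GT}. The passage from arbitrarily large growth to unbounded orbits by a Baire argument is as in \cite{H}.

In \S\ref{S2} we state the assumption, and in \S\ref{S3} we collect some facts on periodic solutions. In \S\ref{S4} we choose the excited sites and construct the normal form. In \S\ref{S5} we find a periodic solution with a large moment, and in \S\ref{S6} a solution which leaves it and empties the chain. The main theorem is proved in \S\ref{S7}.

\subsection*{Notation}
The norm of $\ell^2$ is $\|\cdot\|$, and $\|u\|_N=\|(1+n^2)^{N/2}u\|$. These norms define the Fr\'echet space $\mathcal S$ of rapidly decreasing sequences. A \emph{weight} is a positive sequence $\varphi$ with $|\log(\varphi_{n+1}/\varphi_n)|\le1$. We write $C_0$ for numerical constants, and $C$ for constants independent of the large parameter $\xi$ of \S\ref{S4}. The symbol $o(1)$ refers to $\xi\to\infty$.

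\section{Description of the model and assumptions}\label{S2}

{\bf Hyp.1} {\it We have $\nu\ne0$ and $0<|\beta|\le\beta_0|f|$, where $\beta_0$ is a sufficiently small numerical constant.}

\begin{remark}
In the semiclassical regime of \cite{S} the ratio $\beta/f$ is exponentially small. Here it is fixed: only the initial data depend on our asymptotic parameter.
\end{remark}

Complex conjugation reverses time, and $u_n\mapsto(-1)^n\bar u_{-n}$ changes the sign of $\nu$. After rescaling we may thus assume $f=\nu=1$. The equation is globally well posed in $\ell^2$, and $\|u\|$ is conserved.

A solution solves a linear equation with the real potential $n+|u_n|^2$. The propagator of that equation is unitary, and its norm with respect to $\|\varphi\,\cdot\|$ is at most $e^{|t|}$ for every weight $\varphi$. Hence
\begin{equation}\label{speed}
\begin{gathered}
\|1_{|j|\ge2n}u(t)\|\le\|1_{|j|\ge n}u(0)\|+e^{|t|-n}\|u\|,\\
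\|u(t)\|_N\le C(1+|t|)^N\|u(0)\|_N .
\end{gathered}
\end{equation}

Let $J_n=J_n(2\beta)$ be the Bessel functions and set $u=\mathcal Jc$, where $(\mathcal Jc)_x=\sum_nJ_{x-n}c_n$. The map $\mathcal J$ is real and orthogonal, and $\mathcal J^{\pm1}$ are bounded in all the norms above. Equation \eqref{eq} becomes
\begin{equation}\label{ham}
i\dot c=\frac{\partial H}{\partial\bar c}=nc+\mathcal N(c),\qquad H=\sum_nn|c_n|^2+\frac12\|\mathcal Jc\|_{\ell^4}^4 .
\end{equation}
The quartic part contains $\frac12w_0|c_n|^4$, $2w_j|c_n|^2|c_{n+j}|^2$ and $2w_j'\operatorname{Re}(c_{n-j}\bar c_n^2c_{n+j})$, where
\[
w_j=\sum_xJ_x^2J_{x-j}^2,\qquad w_j'=\sum_xJ_x^2J_{x-j}J_{x+j}.
\]

\begin{lemma}\label{bessel}
We have $w_0=1+O(\beta^2)$, $\sum_{j\ne0}w_j=O(\beta^2)$ and, uniformly in $j\ge1$,
\[
w_j\ge|w_j'|=(1+O(\beta^2))\,\beta^{2j}/j!^2 .
\]
\end{lemma}

\begin{proof}
Recall that $|J_n|\le|\beta|^{|n|}/|n|!$, with equality up to a factor $1+O(\beta^2)$. Thus $|J_{x-j}J_{x+j}|\le\beta^{2j}/j!^2$ for all $x$, and the term $x=0$ dominates in $w_j'$. The other statements follow from $\sum_jw_j=1$ and the Cauchy-Schwarz inequality.
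\end{proof}

\section{Preliminary results. Periodic solutions}\label{S3}

For $T_0\in4\pi\N$ let $\mathcal X_{T_0}$ be the real Banach space of continuous $\ell^2$-valued functions such that
\[
c(t+T_0)=-ic(t),\qquad c(-t)=\overline{c(t)} .
\]

\begin{definition}
A solution $U\in\mathcal X_{T_0}$ of \eqref{ham} is a regular orbit if the equation linearized along $U$ has no nonzero solution in $\mathcal X_{T_0}$. A solution $v$ issues from $U$ if $\|v(t)-U(t)\|$ tends to zero exponentially as $t\to-\infty$.
\end{definition}

The operator $i\partial_t-n$ has a diagonal inverse on $\mathcal X_{T_0}$, of norm at most $C_0T_0$. Hence $U=0$ is a regular orbit. Moreover every solution in $\mathcal X_{T_0}$ satisfies
\begin{equation}\label{decay}
\sup_t\|\varphi U\|\le C_0T_0\sup_t\big\|\varphi\,|\mathcal JU|^3\big\|
\end{equation}
for all bounded weights. The sites where $T_0|\mathcal JU|^2$ is small can be absorbed in the left side, so $U$ decays exponentially in space. By the Fredholm alternative, the linearized operator along a regular orbit has a bounded inverse on $\mathcal X_{T_0}$. By \eqref{speed}, a solution issuing from $U$ decays exponentially in space, uniformly on every half-line $t\le t_0$.

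Let $\mathcal T$ be $i$ times the linearized flow along $U$ from $0$ to $T_0$. The next lemma is proved in the Appendix.

\begin{lemma}\label{floquet}
Let $U$ be a regular orbit.
\begin{itemize}
\item[i.] The spectrum of $\mathcal T$ outside the closed unit disc consists of finitely many eigenvalues of finite multiplicity. On the complementary spectral subspace, $\|\mathcal T^n\|\le e^{C\log^2M}(1+1/M)^n$ for all $n\ge0$ and all large $M$.
\item[ii.] There is $a\in4\N$ with the following property. If $M_0$ is large, then for at least three quarters of the integers $M\in[M_0,2M_0]$ with $M\equiv1\pmod a$, the linearized operator along $U$ has an inverse on $\mathcal X_{MT_0}$ of norm at most $e^{C\log^2M}$.
\end{itemize}
\end{lemma}

\section{Construction of the normal form}\label{S4}

\subsection{The excited sites}
Fix an integer $N\ge1$, a regular orbit $U$, and an integer $D$ which is large depending on $N$. Let $\xi$ be a large integer and set
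\[
h=\xi^{-\xi},\qquad L=h^{-200N},\qquad\omega_1=L^{-2N-3}.
\]
A number $\omega_0\in[h^{100}L^{-2},2h^{100}L^{-2}]$ will be chosen in \S\ref{S5}. We take even integers $s,s',d,R_1,R_2,R_3$ which are given up to $O(1)$ by
\begin{gather*}
s=\sqrt2\,\xi,\qquad s'=\sqrt3\,\xi,\qquad d=D\xi,\\
R_1=R+\sqrt5\,\xi,\qquad R_2=1.1R+\sqrt7\,\xi,\qquad R_3=R+d/4+\sqrt{11}\,\xi,
\end{gather*}
where $R=10^6d$. We set
\[
\eps=\xi^{-d},\qquad\eta=\xi^{-2R}.
\]
Note that $C^\xi=h^{-o(1)}$. The symbol $L^*$ denotes a power of $L$ whose exponent depends only on $N$. Finitely many such powers occur, and we take $D$ so large that they are all smaller than $\eps^{-1/1000}$. The symbol $\eta^{b-}$ denotes $\eta^b\eps^{-C_0}$ with $C_0\le10^3$; it is smaller than $\eta^{b-0.001}$.

Let $\Lambda=\{x_1<\dots<x_{L+11}\}$ be determined by
\begin{gather*}
x_1=\xi^6,\quad x_2-x_1=R_1,\quad x_4-x_3=s,\quad x_6-x_5=R_2,\\
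x_7-x_6=s',\quad x_{10}-x_8=R_3,\quad x_{13}-x_{12}=d,
\end{gather*}
and by the requirement that the following \emph{triples} be arithmetic progressions.
\[
\begin{array}{llll}
\mbox{name}&\mbox{sites}&\mbox{vector}&\mbox{angle}\\ \hline
\mbox{pendulum}&(x_3,x_4,x_5)&\va&\kappa\\
\mbox{clock}&(x_1,x_2,x_3)&\vb_0&\phi_0\\
\mbox{pumps}&(x_5,x_6,x_8),\ (x_4,x_7,x_9)&\vb_1,\vb_2&\phi_1,\phi_2\\
\mbox{locks}&(x_8,x_{10},x_{12}),\ (x_9,x_{11},x_{13})&\vl_1,\vl_2&\vartheta_1,\vartheta_2\\
\mbox{locks}&(x_{i+9},x_{i+10},x_{i+11}),\ 3\le i\le L&\vl_i&\vartheta_i
\end{array}
\]
The vector of a triple is the element of $\Z^\Lambda$ with entries $1,-2,1$ on it. Writing $c_n=\sqrt{I_n}e^{-i\theta_n}$, its angle is the scalar product of this vector with $\theta$. Each triple has an end point which is absent from the preceding ones. We can therefore change the sign of some $c_n$, $n\in\Lambda$, so that the coefficient of $\operatorname{Re}(c_{n-j}\bar c_n^2c_{n+j})$ is negative for the locks and positive for the other triples.

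We divide $\Lambda$ into the clusters
\begin{gather*}
\Lambda_1=\{x_1\},\quad\Lambda_2=\{x_2\},\quad\Lambda_3=\{x_3,x_4,x_5\},\quad\Lambda_4=\{x_6,x_7\},\\
\Lambda_5=\{x_8,x_9\},\quad\Lambda_6=\{x_{10},x_{11}\},\quad\Lambda_7=\{x_{12},\dots,x_{L+11}\},
\end{gather*}
and write $\Lambda_{i,j}=\Lambda_i\cup\dots\cup\Lambda_j$. We call $\Lambda_7$ the \emph{chain} and the other eleven sites \emph{heavy}. The $i$-th \emph{gap} is the interval between $\Lambda_i$ and $\Lambda_{i+1}$; its length is at least $R-d$. Let $\Lambda^\sharp$ be the set of sites within $d/10$ of a heavy site. Since $x_{11}-x_{10}=d/2+O(\xi)$, each heavy site is at distance more than $d/5$ from $x_{12}+d\Z$. In particular
\begin{equation}\label{miss}
\Lambda^\sharp\cap(x_{12}+d\Z)=\emptyset .
\end{equation}

Let $q\in\Z^\Lambda$ vanish on the chain, be orthogonal to the vectors of all the triples, and satisfy
\[
q_{x_{10}}=1,\quad q_{x_{11}}=1+10^6,\quad q_{x_6}=102,\quad q_{x_7}=102+2\cdot10^6,\quad q_{x_2}=q_{x_3}+10^4 .
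\]
Its heavy entries are positive and distinct. Modulo $10^6$ it takes the values $20202$, $10202$, $202$, $102$, $2$, $1$, $0$ on the seven clusters.

Until \S\ref{S7} we replace $c(t)$ by $h^{1/2}c(ht)$. This multiplies the quadratic part of $H$ by $h^{-1}$. In the present section we restrict $H$ to sequences supported in the box $B=[\xi^6/2,\,x_{L+11}+\xi^6/2]$. The heavy actions will be close to $q$, and those of the chain will range from about $\omega_0$ to about $\omega_1$.

\subsection{Local Hamiltonians}
We use action-angle variables first on no site, then on the heavy sites, and finally on all of $\Lambda$. On the remaining sites we write $z_j=c_j$.

\begin{definition}
A term is an expression $g(I)e^{-ik\cdot\theta}z^\alpha\bar z^{\alpha'}$, together with a set of sites, called its support, which contains those of the actions and angles on which it depends. The support of a Poisson bracket is the union of the two supports. The factors $z_j,\bar z_j$ are the legs of the term. Its hull is the smallest interval containing the support and the legs.

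The charge of a site $n$ is $k_n$ or $\alpha_n-\alpha_n'$; the total charge is always zero. The charge $Q(n)$ of the bond $(n,n+1)$ is the total charge on its left. The length $\ell$ of the term is the sum, over the bonds of its hull, of $|Q(n)|$ if $Q(n)\ne0$ and of $2$ if $Q(n)=0$.
\end{definition}

A term commutes with $\sum n|c_n|^2$ if and only if $\sum Q(n)=0$. We then call it \emph{balanced}. In this case, summing over the bonds of the hull,
\begin{equation}\label{length}
\ell=2\sum_{Q(n)\ge0}\max(Q(n),1)=2\sum_{Q(n)\le0}\max(-Q(n),1).
\end{equation}
A term is \emph{neutral} if $|\alpha|=|\alpha'|$.

A sum of terms is \emph{admissible} if $|k|$, the cardinality of the support and the number of legs are bounded independently of $\xi$, and the coefficients are holomorphic with
\[
|g|\le\Gamma\,\xi^{-\ell}.
\]
Here $\Gamma=C^\xi$ in Steps 1--3 below, and $\Gamma=L^*$ in Steps 4--5. Terms with $\ell>10R$ are always moved to a remainder, which will be $O(\eta^4)$.

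The quartic part of $H$ is admissible. Indeed $|J_n|\le e^{2\xi}(2\xi)^{-|n|}$, and a monomial with indices $n_1,\dots,n_4$ has $\ell\le\sum|n_i-x|$ for every $x$. Poisson brackets of admissible sums are admissible on slightly smaller domains. Indeed, if two terms do not commute then their hulls meet, and bond by bond the length of the bracket is at most the sum of the two lengths. Summation over the contracted index and over the supports costs a power of $\xi$.

We shall use the Birkhoff procedure in the following form. Let the unperturbed Hamiltonian be $K_0(I)+\sum V_j(I)|z_j|^2$, on a domain where $\|z\|<r$. A term with $n$ legs has \emph{order} at least $m$ if $|g|\le\Gamma r^{m+2-n}$. Orders add under brackets, and we assume that the perturbation has order at least $1$. A term is cancelled by the time-one map of a generator, obtained by dividing the term by
\begin{equation}\label{divisor}
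k\cdot\nabla K_0+\sum_j(\alpha_j-\alpha_j')V_j
\end{equation}
and by $\pm i$. If this divisor has modulus at least $1/\Gamma$, only terms of higher order are created. Thus any class of terms with such divisors can be removed up to an order $m$ with $r^m\le\eta^5$.

The generators are admissible. To see this when \eqref{divisor} depends on an action outside the support, expand its inverse once in the corresponding term of the unperturbed Hamiltonian; the size of that term pays for the larger hull. The domains shrink by constant factors, which we do not record. All the transformations commute with complex conjugation and with multiplication by a phase.

\subsection{Five changes of variables}
The number of iterations depends on $D$ in Steps 1--3, where it only affects $C$. It is numerical in Steps 4--5.

\emph{Step 1.} On a fixed large ball of $\ell^2$ we remove the monomials which are not balanced. The divisors are nonzero multiples of $h^{-1}$, so each iteration gains a factor $C^\xi h$. We obtain $h^{-1}\sum n|c_n|^2$, the balanced quartic terms, and $h$ times a balanced admissible polynomial. From now on all the terms are balanced, and $\sum n|c_n|^2$ plays no role.

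\emph{Step 2.} We introduce action-angle variables at the heavy sites, on the domain
\begin{equation}\label{wide}
|I_n-q_n|<1/\xi,\qquad|\operatorname{Im}\theta_n|<1,\qquad\|z\|<h^{1/20}.
\end{equation}
The \emph{block} of $n\in\Lambda$ consists of the sites $j\neq n$ within distance $\xi/3$ of $n$ if $n\in\Lambda_{3,5}$, and within $d/10$ otherwise. A balanced term with support $\{n\}$ cannot have exactly one leg. With $\zeta_j=e^{i\theta_n}z_{n+j}$, the terms with support $\{n\}$ and at most two legs, lying in the block, add up to
\[
F_n(I_n)+\sum_{j\ne0}V_j^0(I_n)|\zeta_j|^2+2\sum_{j>0}W_j(I_n)\operatorname{Re}(\zeta_j\zeta_{-j}).
\]
By Lemma \ref{bessel}, $F_n$, $V^0_j$ and $W_j$ equal $w_0I_n^2/2$, $2w_jI_n$ and $w_j'I_n$ up to relative errors $C^\xi h$.

The flow of $\sum_{j>0}\gamma_j(I_n)\operatorname{Im}(\zeta_j\zeta_{-j})$ preserves $I_n+\sum|\zeta_j|^2$. To first order in $\zeta$ it is a hyperbolic rotation of each pair $\zeta_j,\bar\zeta_{-j}$. With $\tanh\gamma_j=\pm2W_j/(2F_n'-V_j^0-V_{-j}^0)$, its time-one map turns the expression above into $F_n(I_n)+\sum V_j|z_j|^2$ plus terms with more legs, where
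\begin{equation}\label{Vj}
V_j=2w_{j-n}I_n\,(1+O(\beta^2)),\qquad|\partial V_j/\partial I_n|\le C_0w_{j-n}.
\end{equation}

This map preserves admissibility. Its Taylor expansion in $z$, up to any fixed degree, is a finite Duhamel series made of brackets with the generator and of the linear rotations. The rotations multiply a leg by $1$, $\cosh-1$ or $\sinh$ of a multiple of $\gamma_j$, and $|\gamma_j|\le C^\xi\xi^{-2j}$. The part of the Hamiltonian without legs in the blocks is unchanged.

\emph{Step 3.} We take as unperturbed Hamiltonian the sum of the expressions just obtained, and $r=h^{1/20}$. All other terms with at most two legs have $\ell\ge\xi/3$, so the perturbation has order at least $1$. We remove the terms which have $k\cdot q\ne0$ and at most three legs in $\Lambda^\sharp$. Their divisors are $w_0\,k\cdot q+O(\beta^2)+o(1)$, and exceed $1/2$ in modulus by Hyp.1.

\emph{Step 4.} We introduce action-angle variables on the chain, restrict $z$ to $\|z\|<\eps^{1/100}$, and repeat Step 2 at each site of the chain.

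\begin{lemma}\label{select}
Consider a balanced term with at most three legs, $\ell\le10R$ and $k\cdot q=0$. Let $Q_i$ be the sum of $k$ over $\Lambda_{1,i}$. Then
\begin{equation}\label{pairs}
Q_1+Q_2=Q_3+Q_4=Q_5+Q_6=0 .
\end{equation}
If the support lies in $\Lambda_{5,7}$, then $k=m_1\vl_1+m_2\vl_2+k'$, with $m_1,m_2\in\Z$ and $k'$ supported in the chain. If the support lies in one heavy cluster, then $k\in\Z\va$, and the term has either no legs or the two legs $z_j\bar z_j$.
\end{lemma}

\begin{proof}
We have $|Q_i|\le14$, because $\ell\le10R$. Summation by parts gives
\[
k\cdot q\equiv10^4(Q_1+Q_2)+100(Q_3+Q_4)+(Q_5+Q_6)\pmod{10^6},
\]
which proves \eqref{pairs}. If the support lies in $\Lambda_{5,7}$, the numbers $2k_{x_8}+k_{x_{10}}$ and $2k_{x_9}+k_{x_{11}}$ have sum zero. Their combination with coefficients $q_{x_{10}}\ne q_{x_{11}}$ is $k\cdot q=0$, so both vanish.

If the support lies in one heavy cluster, \eqref{pairs} gives $\sum k_n=0$. Together with $k\cdot q=0$ this forces $k\in\Z\va$. The statement on the legs follows because the term is balanced.
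\end{proof}

Hence the terms with at most two legs and hull shorter than $d/20$ add up to
\[
H_0=K_0(I,\kappa)+\sum_jV_j(I,\kappa)|z_j|^2 .
\]
Here $K_0$ is a sum of functions of single heavy clusters and of single sites of the chain, and its Hessian in $I$ is $w_0+o(1)$. Formula \eqref{Vj} holds within distance $d/20$ of each $n\in\Lambda_{6,7}$. Indeed, a generator of Step 3 with support $\{n\}$ and at most two legs has its legs outside the block. Near the other heavy sites \eqref{Vj} holds up to $O(h^{1/30})$.

In \S\ref{S5} we shall choose, in terms of $H_0$ only, a vector $I^0$ whose heavy entries are $q_n+O(h^{1/10})$ and which solves, for $\omega=\omega_0$,
\begin{equation}\label{curve}
\partial K_0/\partial I_n=\omega\quad(n\in\Lambda_7),\qquad\vl_1\cdot\nabla K_0=\vl_2\cdot\nabla K_0=0 .
\end{equation}
For $\omega\in[\omega_1/2,2\omega_0]$ these equations have an analytic solution
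\[
I^0(\omega)=I^0+\mu_1\vb_1+\mu_2\vb_2+\sum_i\sigma_i\vl_i .
\]
In fact, the first equations give $I_n=(1+o(1))\omega/w_0$ on the chain. This determines $\sigma$ by two summations, and $|d\sigma_i/d\omega|\le C_0L^2$. The last two equations determine $\mu_1,\mu_2$, with the same bound, since their Jacobian is $w_0+o(1)$. The heavy actions vary only by $O(h^{100})$.

\emph{Step 5.} We restrict the actions in $\Lambda_{5,7}$ to the tube where $|I_n-I^0_n(\omega)|<\omega/\xi$ for some $\omega$. We take $H_0$ as unperturbed Hamiltonian and $r=\eps^{1/100}$. We remove the terms which are not neutral, have support in $\Lambda_{5,7}$, and have at most three legs, none of them in $\Lambda^\sharp$. Such terms commute with the part of $H_0$ which depends on $\kappa$. By Lemma \ref{select}, \eqref{Vj} and \eqref{curve}, their divisors are $\omega(\sum k_n+O(\beta^2)+o(1))$, and exceed $\omega/2$ in modulus.

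The generators of Steps 4 and 5 have $k\cdot q=0$ and no legs in $\Lambda^\sharp$. Thus the property gained in Step 3 is preserved, and Lemma \ref{select} remains applicable throughout.

\subsection{The resulting Hamiltonian}
Let $\Psi$ be the composition of the five transformations. We write
\[
H\circ\Psi=h^{-1}\sum n|c_n|^2+K(I,\theta)+Z(I,\theta,z)+O(\eta^4),
\]
where $Z$ collects the terms with legs. Let $B'$ be the part of $B\setminus\Lambda$ to the right of the midpoint of the fifth gap.

\begin{theorem}\label{normal}
The following properties hold.
\begin{itemize}
\item[i.] $C^{-1}\|\varphi c\|\le\|\varphi\Psi(c)\|\le C\|\varphi c\|$ for every weight $\varphi$.
\item[ii.] The terms of $Z$ which are not neutral are $O(\eta^{2-})$, $O(\eta^{3/2-})$ and $O(\eta^{1/2-})$ if they have one, two and three legs respectively. The only exception consists of terms with support in $\Lambda_{5,7}$ and two legs in $B'$, which are $O(\eta^{1-})$.
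\item[iii.] $K=K_p+K_c+K_d+K_l+O(\eta^{2-})$. The four summands are even in the angles, depend on the actions in $\Lambda_{1,4}$, $\Lambda_{1,3}$, $\Lambda_{3,5}$, $\Lambda_{4,7}$ respectively, and
\begin{align*}
K_p(I,\kappa)&=F_p(I)+G\,(\cos\kappa+O(h)),\\
K_c(I,\kappa,\phi_0)&=G_0\,(\cos\phi_0+O(h)),\\
K_d(I,\kappa,\phi_1,\phi_2)&=G_1\,(\cos\phi_1+O(h))+G_2\,(\cos\phi_2+O(h)),\\
K_l(I,\vartheta)&=F(I)+\sum_ig_i(1-\cos\vartheta_i)+O\Big(\eps^{1/2}\sum_i|g_i\vartheta_i^2|\Big).
\end{align*}
The first error in $K_d$ does not depend on $\phi_2$. The first three formulas hold on the domain \eqref{wide}.
\item[iv.] The coefficient $G$, $G_m$ or $g_i$ of the triple $(n-j,n,n+j)$ is
\[
2|w_j'|\,I_n\sqrt{I_{n-j}I_{n+j}}\,(1+\rho_1+\rho_2).
\]
Here $\rho_1=O(h^{1/6})$ for heavy actions as in \eqref{wide} and actions of the chain in the unit disc. Moreover $\rho_2=O(\eps^{1/200})$ in the tube, and $\rho_2=0$ unless the triple is a lock.
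\end{itemize}
\end{theorem}

In particular, by Lemma \ref{bessel},
\begin{gather*}
G=h^{2\sqrt2+o(1)},\quad G_0=\eta h^{2\sqrt5+o(1)},\quad G_1=\eta^{1.1}h^{2\sqrt7+o(1)},\quad h^7G_1\le G_2\le G_1,\\
\eta\eps^2\le g_1,g_2\le\eta,\qquad\eps^3\le g_i\le\eps\quad(i\ge3).
\end{gather*}

\begin{proof}
i. On each hull a weight varies by a factor at most $C^\xi$. So the vector fields of Step 1 are bounded by $C^\xi h\|\varphi c\|$ in the weighted norm. In Steps 3 and 5 each term of a generator has a site $n$ in its support, and $\varphi_n\le\Gamma\|\varphi c\|$; the vector field is then bounded by $\Gamma r^2\|\varphi c\|$. In Steps 2 and 4 we use $|\gamma_j|e^{2j}\le C$ and $|\dot I_n|\le C\|z\|^2\le I_n$. Gronwall's inequality concludes.

ii. A term which is not neutral has $\sum k_n\ne0$. Hence either its support meets the chain, or $Q_6=-Q_5\ne0$; in both cases the support meets $\Lambda_{6,7}$. If the term has at most three legs and has survived Step 5, then it has a leg in $\Lambda^\sharp$ or its support meets $\Lambda_{1,4}$. Its hull therefore contains a gap, up to $d$ bonds. This proves the bound for three legs.

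For one or two legs we may assume, by conjugation, that they are factors $z_j$. The bonds of the $i$-th gap then have charge at least $Q_i$, and we apply the first formula in \eqref{length}.

Suppose that the support meets $\Lambda_{1,4}$. The hull contains the fourth and fifth gaps. By \eqref{pairs}, either $Q_4\ge0$, or the third gap has positive charge and thus lies in the hull. The same alternative holds for the fifth and sixth gaps. Hence $\ell\ge4(R-d)$.

Suppose now that the support lies in $\Lambda_{5,7}$. By Lemma \ref{select} and balance, a single leg would lie in $x_{12}+d\Z$. By \eqref{miss} such terms have been removed. Let there be two legs. If $|Q_5|\ge2$ then $\ell\ge4(R-d)$. If $|Q_5|\le1$, the support meets the chain. In this case $\ell\ge2R-4d$: for $Q_5\neq0$ one gap has positive charge, and for $Q_5=0$ we use the sixth gap and the leg in $\Lambda^\sharp$. If moreover one leg is outside $B'$, then the right half of the fifth gap and the whole sixth gap have nonnegative charge, and $\ell\ge3(R-d)$.

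iii. For a term without legs, $k$ is an integer combination of the vectors of the triples. This is clear if the support lies in the chain. Otherwise we subtract a bounded combination and reach a bounded vector supported on $x_2,x_3,x_4,x_6,x_7,x_{10},x_{11}$. The six differences of these points with $x_3$, divided by $\xi$, tend to rationally independent numbers. So for large $\xi$ a balanced vector of this kind is zero.

By \eqref{length}, a term is $O(\eta^{2-})$ if its hull contains three gaps, or two gaps whose charges are not $\pm(1,-1)$. By \eqref{pairs}, each remaining term either contains at most one gap, of charge zero, or has support in $\Lambda_{1,3}$, $\Lambda_{3,5}$ or $\Lambda_{5,7}$ and gap charges $\pm(1,-1)$. This gives the decomposition. We now compare the lengths of the Fourier modes, up to sign.

In $K_p$ the mode $m\va$ has $\ell\ge2|m|s$. In $K_c$ the mode $\vb_0+m\va$ has $\ell\ge2R_1+2|m|s$.

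In $K_d$ the modes are $(1-m_2)\vb_1+m_2\vb_2+m\va$. Their charges on the six intervals between $x_3,\dots,x_9$ are
\[
m,\quad m_2-m,\quad1,\quad2m_2-1,\quad-1,\quad-m_2,
\]
and these intervals have lengths $s,s,R_2,s',R_2-s',s+2s'$. The minimal length is $2R_2$ for $\vb_1$ and $2R_2+2s+2s'$ for $\vb_2$. The other modes exceed the first value by at least $2s$ if $m_2=0$, and the second value by at least $2s$ if $m_2\ne0$.

In $K_l$ the modes are $\sum m_i\vl_i$. If $m_1=m_2=0$, a nonzero mode other than a single lock has $\ell\ge4d$. The case $m_1=-m_2\ne0$ has two gaps of charge zero and has been discarded. If $m_1+m_2=1$, the charge between $x_{10}$ and $x_{11}$ is $2m_2-1$, and the charges of the intervals of the chain add up to $-m_2$. Up to $C_0\xi$, the minimal length is then $2R_3$ for $\vl_1$, $2R_3+d$ for $\vl_2$, and at least $2R_3+2d$ for all other modes. Together with iv, this proves the four formulas.

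iv. Step 1 changes the coefficient by a relative amount $C^\xi h$, and Steps 2 and 4 do not change it. Consider a bracket of Step 3 or 5 which contributes to it, and let the lengths of its two factors add up to $2j+t$. Call a bond \emph{plain} if it lies in $[n-j,n+j]$ and in just one of the two hulls. A plain bond has charge $1$ on one side of $n$ and $-1$ on the other. The other bonds contribute at most $2t$ to the sum of the lengths.

Since the hulls are intervals, one of the factors has plain bonds on at most one side of $n$. It is balanced, so it has at most $2t$ plain bonds, and its hull is not longer than $4t$. It also has at most one leg outside $\Lambda$, the contracted one.

In Step 3, if $t<\xi/5$, this factor involves at most one site of $\Lambda$, and by balance all its charges vanish. Then both factors have $k\cdot q=0$. In Step 5, if $t<d/100$, balance and Lemma \ref{select} show that this factor has no legs; then the other one has none either. In both cases neither factor is a generator, which is absurd. So the bracket gains $C^\xi h^{1/5}$ in Step 3 and $L^*\eps^{1/100}$ in Step 5. Finally, Steps 4 and 5 only create terms whose support meets $\Lambda_{6,7}$.
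\end{proof}

In the variables $I,\theta,z$ we henceforth remove the rotation $e^{-int/h}$. This only makes the remainder depend on time.

\section{A periodic solution with a large moment}\label{S5}

\subsection{Choice of the period}
Let $\lambda^2=12w_0|w_s'|q_{x_4}\sqrt{q_{x_3}q_{x_5}}$, so that $h^2\le\lambda\le h$ and $\lambda^2=(6+o(1))w_0G$. Let $\kappa_*(t)=4\arctan e^t$ be the separatrix of $\kappa''=\sin\kappa$. We fix a numerical constant $\alpha_*>0$ such that the sinusoid
\begin{equation}\label{melnikov}
\mathsf M(\psi)=\int_{\mathbb R}\kappa_*'(t)\sin\big(\psi+\alpha_*t+\kappa_*(t)/6\big)\,dt
\end{equation}
is not identically zero. Any small $\alpha_*$ will do, since $\int_0^{2\pi}e^{i\kappa/6}d\kappa\ne0$.

Set $\omega_0=\pi/(2hMT_0)$, where $M\equiv1\pmod a$ runs over the interval $[M_0,2M_0]$ for which $\omega_0$ has the prescribed size. Choose a frequency vector $\Omega$ with entries in $\omega_0(1+4\Z)$ such that:
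\begin{itemize}
\item[-] $\Omega_n=\omega_0$ on the chain, and $|\Omega_n-w_0q_n|\le C_0\omega_0$ for $n\ne x_1$;
\item[-] $\Omega$ is orthogonal to $\va,\vb_1,\vb_2$ and to all the $\vl_i$;
\item[-] $|\vb_0\cdot\Omega-\alpha_*\lambda|\le C_0\omega_0$.
\end{itemize}
This is done by rounding at $x_2,x_6,x_7,x_{10},x_{11}$ and solving for the other entries. Let $I^0$ solve $\nabla K_0(I^0,0)=\Omega$. We claim that $M$ can be chosen so that Lemma \ref{floquet}.ii applies and
\begin{equation}\label{nonres}
\dist\big(V_j(I^0,0)/\omega_0,\,1+4\Z\big)\ge\xi^{-2}\qquad(j\in B\setminus\Lambda).
\end{equation}

Outside $\Lambda^\sharp$ this follows from \eqref{Vj}. For each of the $O(\xi)$ sites $j\in\Lambda^\sharp$ we have
\[
|V_j(I^0,0)/\omega_0-Mv_j|\le C_0|\nabla V_j|+o(\xi^{-2}),
\]
where $v_j=O(h)$ does not depend on $M$. The proportion of the $M$ for which $Mv_j$ is within $\rho\le1/2$ of $1+4\Z$ is at most $C_0\rho+o(1/\xi)$. Since $\sum_{\Lambda^\sharp}|\nabla V_j|\le C_0\beta^2$, Hyp.1 implies that \eqref{nonres} excludes less than a quarter of the $M$. This proves the claim. We fix such an $M$ and perform Step 5.

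Let $I^*=I^0+O(\eps^{1/100})$ solve $\nabla(K_p+K_l)(I^*,0)=\Omega$. By Theorem \ref{normal}, the function $(I,\theta,z)=(I^*,\Omega t,0)$ solves the equations in the box up to $O(\eta^{1-})$. It belongs to the rescaled space $\mathcal X_{MT_0}$. In this space the corrections $\delta I$ and $\delta\theta$ are periodic, and are even and odd respectively.

The linearized operator is within $\eps^{1/200}$ of that of $H_0$, and the latter has an inverse bounded by $L^*$. For $z$ this is \eqref{nonres}. For $I,\theta$, eliminating $\delta I$ leaves the Dirichlet problem on half a period for the coercive operator
\[
-(\partial_I^2K_0)^{-1}\frac{d^2}{dt^2}+(1+o(1))\,G\,\va\otimes\va .
\]
The contraction principle gives a periodic solution $Y^0$ of the equation in the box, within $\eta^{1-}$ of $(I^*,\Omega t,0)$. Its linearized operator has an inverse bounded by $L^*$.

\subsection{Coupling with the orbit $U$}
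We write $c=1_{B^c}X+Y$, with $X\in\ell^2(\Z)$ and $Y\in\ell^2(B)$. Then $c$ solves the rescaled equation on $\Z$ if
\begin{equation}\label{system}
\begin{aligned}
i\dot X&=h^{-1}nX+\mathcal N(X)+1_{B^c}[\mathcal N(c)-\mathcal N(X)],\\
i\dot Y&=h^{-1}nY+1_B\,\mathcal N(Y)+1_B[\mathcal N(c)-\mathcal N(Y)].
\end{aligned}
\end{equation}
Let $\partial B$ be the set of sites within $\xi^6/8$ of the ends of $B$. Up to cubic forms of norm $e^{-\xi^6/C}$, the two coupling terms are cubic forms in the restrictions of $X,Y$ to $\partial B$.

Set $\delta=e^{-\xi^5}$ and $\delta_1=e^{-\xi^3}$. In the nonlinear terms of \eqref{system}, written for $X-U$ and $Y$, we retract radially $X-U$ onto the ball of radius $\delta_1$ and $Y$ onto a fixed large ball. In the coupling terms we also retract the restrictions to $\partial B$ onto the ball of radius $\delta$. In this \emph{truncated system} the coupling terms are bounded by $\delta^2$ and have Lipschitz constant $\delta$. The part of $\mathcal N(X)$ which is nonlinear in $X-U$ has Lipschitz constant $h^{-1}\delta_1$.

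The truncation will be removed by means of the weight $\varphi_j=\min(e^{\dist(j,\Lambda)},\delta^{-2})$. If $Y$ is in the domain of the normal form and $\|z\|\le\eta^{0.86}$, then
\begin{equation}\label{tail}
\|\varphi\,\mathcal N(Y)\|\le Ce^{\xi^2}+\eta^{1.7}\|\varphi Y\| .
\end{equation}
Indeed, Theorem \ref{normal}.i with the weight $\min(\varphi,\eta^{-0.86})$ shows that $|(\mathcal JY)_j|\le C\eta^{0.86}$ when $\dist(j,\Lambda)\ge\xi^2$.

\begin{theorem}\label{periodic}
System \eqref{system} has a solution $(X^+,Y^+)$ within $e^{\xi^3}\delta^2$ of $(U,Y^0)$ such that $U^+=1_{B^c}X^++Y^+$ is a regular orbit in $\mathcal X_{MT_0}$. It satisfies $\|\varphi Y^+\|\le e^{2\xi^2}$. In the original variables,
\[
\mathcal M_{1+1/N}(\mathcal JU^+(0))\ge h^{-1}.
\]
\end{theorem}

\begin{proof}
The linearized operators along $U$ and $Y^0$ have inverses bounded by $e^{\xi^{5/2}}$. So the truncated system has a solution at the stated distance, by contraction. We invert $i\partial_t-h^{-1}n$ as in \eqref{decay} and use \eqref{tail}, and obtain the bound on $\varphi Y^+$. Thus $X^+$ and $Y^+$ are $o(\delta)$ on $\partial B$, and the truncation does not act.

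Up to $O(\delta)$, the linearized operators along $U$ and $U^+$ are block diagonal with respect to $B$ and $B^c$, with the same block on $B^c$. This block is invertible because the operator along $U$ is. The other block along $U^+$ is the operator along $Y^0$. Hence $U^+$ is regular.

Finally, by Theorem \ref{normal}.i the moment is at least $C^{-1}h\,\omega_0L^{2+1/N}\ge C^{-1}h^{-99}$.
\end{proof}

Set
\[
T=\eta^{-1.11}.
\]
According to Lemma \ref{floquet}.i we split $X-U=X^u+X^c$, where $X^u$ lies in the finite-dimensional unstable space. The same lemma provides time-dependent norms $|\cdot|$, equivalent to $\|\cdot\|$ within a factor $e^{\xi^{5/2}}$, with the following property. The linearized flow expands $|X^u|$ at a rate at least $1/(Ch)$, and $|X^c|$ at a rate at most $1/T$.

We denote by $\Delta$ the difference of two solutions of the truncated system. By the Lipschitz bounds above, the cone
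\begin{equation}\label{oldcone}
\|\Delta Y\|+|\Delta X^c|\le|\Delta X^u|
\end{equation}
is forward invariant, and in it $|\Delta X^u|$ grows at a rate larger than $1$. If $Y,X^c$ are given at a time $t_0$, the map $X^u(t_0)\mapsto X^u(t_1)$, $t_1>t_0$, is therefore expanding. In finite dimension such a map is a homeomorphism. So we may prescribe $X^u$ at the final time. Two solutions with the same $X^u(t_1)$ satisfy
\begin{equation}\label{slave}
|\Delta X^u|\le\|\Delta Y\|+|\Delta X^c|\qquad\mbox{on }[t_0,t_1].
\end{equation}

\section{Arnold diffusion}\label{S6}

\subsection{The reference motion}
Let $\omega(t)=\omega_0$ for $t\le0$ and $\omega(t)=\omega_0-(\omega_0-\omega_1)t/T$ for $t\ge0$. Let
\[
I^*(\omega)=I^*+\mu_1^*\vb_1+\mu_2^*\vb_2+\sum_i\sigma_i^*\vl_i
\]
solve \eqref{curve} with $F$ in place of $K_0$. This curve is within $\eps^{1/100}$ of $I^0(\omega)$, together with two derivatives. We measure the deviation from it by
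\[
\En=K_l(I,\vartheta)-F(I^*(\omega))-\nabla F(I^*(\omega))\cdot(I-I^*(\omega)).
\]
When $|\vartheta_i|\le1$ for all $i$, this is comparable with
\[
\sum_{n\in\Lambda_{4,7}}|I_n-I_n^*(\omega)|^2+\sum_ig_i\vartheta_i^2 .
\]
We write
\[
I=I^*+p\,\va+\sum_{m=0}^2\mu_m\vb_m+\sum_i\sigma_i\vl_i+I^\perp,
\]
with $I^\perp$ supported on $x_2,x_3,x_4,x_6,x_7,x_{10},x_{11}$. In place of $p$ we use the coordinate $y=\lambda^{-1}\va\cdot\nabla K_p(I,0)$.

\begin{definition}
A solution of the truncated system is controlled at time $t$ if
\[
\En\le\eta^{1.05},\quad\max|\vartheta_i|\le1,\quad\|z\|\le\eta^{0.87},\quad|\mu_0|+|I^\perp|\le h^{50},\quad|y|\le3 .
\]
\end{definition}

The first condition implies $|\vartheta_i|=o(1)$, so the second one cannot be the first to fail. For a controlled solution, $(I,\theta)$ obeys the equations of $K_p+K_c+K_d+K_l$ up to $O(\eta^{1.7})$. In particular
\begin{equation}\label{pump}
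\dot\mu_m=G_m(\sin\phi_m+o(1)),\qquad\dot I^\perp=O(\eta^{1.7-}),
\end{equation}
where the $G_m$ may be taken as constants.

\begin{theorem}\label{transfer}
For every $T_1\ge T$ the truncated system has a solution on $[-T_1,2T]$ which is controlled on $[-T_1,T]$. For $t\le0$ its distance from $(X^+,Y^+)$ is at most $e^{\xi^3+\lambda t/2}$, and at time $2T$ it has the same $X^u$ as $(X^+,Y^+)$.
\end{theorem}

We need two lemmas for the proof.

\subsection{The empty sites}
As $\omega$ decreases, $2\omega$ crosses the frequencies of some empty sites close to $\Lambda_6$, and the exceptional terms of Theorem \ref{normal}.ii become resonant. We show that these resonances are crossed too quickly to matter.

\begin{lemma}\label{empty}
Let a solution be controlled on $[0,t_1]$, $t_1\le T$, and let $\|z(0)\|\le\eta^{1-}$. Then $\|z\|\le\eta^{0.89-}$ on $[0,t_1]$.
\end{lemma}

\begin{proof}
Let $\Theta_j$ be the affine function of $j$ which agrees with $\theta$ at $x_{12}$ and $x_{13}$. The bound on $\En$ gives $\dot\Theta_j=\omega+O(\eta^{1/2-})$ on $B$, and $\theta_n=\Theta_n+O(\eta^{1/2-})$ on the chain. Put $\zeta_j=e^{i\Theta_j}z_j$ for $j\in B'$.

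Let $A(\omega)$ be the Hermitian matrix of the neutral terms with support in $\Lambda_{6,7}$ and two legs in $B'$, evaluated at $I=I^*(\omega)$, $\theta=0$. By Lemma \ref{select} these terms contain no heavy angle. The other neutral terms with two legs, one of them in $B'$, have a hull longer than $R/2-d$. Since all terms are balanced, Theorem \ref{normal}.ii gives
\begin{align*}
i\dot\zeta&=(A(\omega)-\omega)\zeta+O(\eta^{1/4-}\|z\|+\eta^{2-}),\\
\frac d{dt}\|z\|^2&=\operatorname{Re}\langle b,\zeta\otimes\zeta\rangle+O(\eta^{1.3}\|z\|^2+\eta^{2-}\|z\|).
\end{align*}
The vector $b$ collects the exceptional terms. It depends only on $\vartheta$ and on the actions in $\Lambda_{5,7}$. Hence $\|b\|\le\eta^{1-}$ and $\|\dot b\|\le\eta^{3/2-}$.

Let $S=A\otimes1+1\otimes A-2\omega$ and $\gamma=\eta^{0.12}$. Define
\[
\mathcal Z=\|z\|^2-\operatorname{Re}\langle b,i(S+i\gamma)^{-1}\zeta\otimes\zeta\rangle=(1+o(1))\|z\|^2 .
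\]
Since $(S+i\gamma)^{-1}S=1-i\gamma(S+i\gamma)^{-1}$, we obtain
\begin{equation}\label{gron}
\dot{\mathcal Z}\le\big(\eta^{1-}\gamma\|(S+i\gamma)^{-1}\|+\eta^{1.13-}\big)\mathcal Z+\eta^{2-}\sqrt{\mathcal Z}.
\end{equation}

The matrix $A(\omega)$ is within $\eps^{1/200}$ of $\operatorname{diag}(V_j)$, together with its derivative. By \eqref{Vj} we have $V_j\ge0$. Near the chain $|dV_j/d\omega|\le C_0\beta^2$, and near $\Lambda_6$ we have $|dV_j/d\omega|\le C_0L^2V_j$, which is $o(1)$ if $V_j\le4\omega$. A normalized eigenvector with eigenvalue at most $3\omega$ has norm at most $L^*\eps^{1/200}$ on the sites where $V_j>4\omega$. So the analytic eigenvalue branches of $A(\omega)$ have slope at most $1/2$ in modulus whenever they are below $3\omega$.

It follows that an eigenvalue of $S$ has slope at most $-1$ whenever its modulus is below $\omega_1/2$. There are at most $L^*$ eigenvalues, hence
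\[
\int_0^T\gamma\|(S+i\gamma)^{-1}\|\,dt\le L^*\gamma T .
\]
The coefficient of $\mathcal Z$ in \eqref{gron} thus has integral $O(\eta^{0.01-})$. Gronwall's inequality gives $\|z\|\le\eta^{1-}+\eta^{2-}T$.
\end{proof}

\subsection{The turns of the pendulum}
Let $P=(\kappa,y)$. We write $|P|$ for the distance from the saddle $\kappa\in2\pi\Z$, $y=0$. Near the saddle we use the coordinates $y_\pm=y\pm\kappa$, and we set $\mathcal U=\{|y_\pm|\le1/10\}$. Let $\tilde\theta=\theta-\kappa\va/6$ and $\tilde\phi_m=\vb_m\cdot\tilde\theta$, all angles being lifted to $\mathbb R$. Then
\begin{equation}\label{jump}
\phi_0=\tilde\phi_0+\kappa/6,\qquad\phi_1=\tilde\phi_1+\kappa/6,\qquad\phi_2=\tilde\phi_2-\kappa/3 .
\end{equation}

Consider the solutions which agree with $(X^+,Y^+)$ in $X^u$ at time $2T$, and in all the other coordinates except $y_+$ at time $-T_1$. They form a continuous family with parameter $y_+(-T_1)$. For two of them we set
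\[
|\Delta|_c=\eps^{-1/5}|\Delta(\mu,\sigma,I^\perp)|+\eps^{1/5}|\Delta\tilde\theta|+\eta^{-1/2}\|\Delta z\|+|\Delta X^c| .
\]
Let a prime denote the derivative with respect to $\lambda t$. For controlled solutions, Theorem \ref{normal} and \eqref{slave} give
\begin{equation}\label{pend}
\begin{gathered}
\kappa'=y+\dots,\qquad y'=\sin\kappa+\dots,\qquad\tilde\phi_m'=\alpha_m+\dots,\\
|\Delta|_c'\le\eps^{1/10}(|\Delta|_c+|\Delta P|).
\end{gathered}
\end{equation}
The dots stand for terms which are $o(|P|)+O(h^{-4}G_0)$, and whose differences are bounded by $o(|\Delta P|)+\eps^{1/10}|\Delta|_c$. The $\alpha_m$ depend only on $\mu,\sigma,I^\perp$. We have $\alpha_1,\alpha_2=O(h^{48})$, while $\alpha_0=\alpha_*+o(1)$ does not depend on $\sigma$.

For the inequality in \eqref{pend}, note that $\mu,\sigma,I^\perp$ commute with $K_p$, and that all other terms of $K$ which depend on the angles are $O(\eps)$. Moreover the neutral quadratic terms of $Z$ are Hermitian, so they do not increase $\|\Delta z\|$ when $I,\theta$ are frozen.

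By \eqref{pend}, solutions can leave $\mathcal U$ only through the faces $y_+=\pm1/10$, and they do so transversally. As long as two solutions stay in $\mathcal U$, the cone
\begin{equation}\label{cone}
|\Delta y_-|+|\Delta|_c\le|\Delta y_+|
\end{equation}
is invariant, and in it $|\Delta y_+|'\ge|\Delta y_+|/2$.

Let $\tau_1=h^{-5}$ and $\tau_2=h^{-20}$. We say that an interval of parameters is \emph{ready} at time $t$ if:
\begin{itemize}
\item[-] its solutions are in $\mathcal U$ during $[t-\tau_1/5,t+\tau_1/4]$;
\item[-] any two of them satisfy \eqref{cone} at time $t$;
\item[-] the solutions at its end points are on opposite faces $y_+=\pm1/10$ at time $t+\tau_1/4$.
\end{itemize}
In this case, at time $t$ they all have $|P|\le Ch^{-4}G_0$, and they differ by less than any power of $\eta$.

\begin{lemma}\label{turn}
Let an interval be ready at time $t\le T$, and let its solutions satisfy at that time
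\begin{equation}\label{better}
\En\le\eta^{1.08},\qquad\|z\|\le\eta^{0.88},\qquad|\mu_0|+|I^\perp|\le h^{90}.
\end{equation}
Let $\tau\in[\tau_1,\tau_2]$. Then some subinterval is ready at a time $t'=t+\tau+O(1/\lambda)$. Its solutions are controlled on $[t,t']$. They stay in $\mathcal U$ except for one turn along the separatrix $\kappa_*$, which takes place at time $t'-\tau_1/4$.
\end{lemma}

\begin{proof}
For controlled solutions we have $|\dot\En|\le\eta^{1.6}$, $\frac d{dt}\|z\|\le\eta^{1.8}$ and \eqref{pump}. So all our solutions remain controlled for a time $2\tau_2$, as long as $|y|\le3$. In the rest of the proof we measure time in units of $1/\lambda$; in these units $\tau_1\ge h^{-3}$.

Let $E$ be the difference between $K_p$ and its value at the saddle with the same $\mu,I^\perp$. Its differential vanishes at the saddle, and
\begin{equation}\label{energy}
E'=\frac{G_0}6\,\big(y\sin\phi_0+o(|P|)\big).
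\end{equation}
Differences of the error are bounded by $o(|\Delta P|+|P||\Delta\phi_0|)+\eps^{1/10}|\Delta|_c$. At time $t$ we have $E=o(G_0)$.

\emph{Choice of the subinterval.} By connectedness, the time of exit through $y_+=1/10$ takes every value in $[t+\tau_1/4,t+2\tau_2]$. After leaving, a solution follows $\kappa_*$ up to $o(1)$, crosses $\kappa=\pi$ at some time $t_*$, and returns to $\mathcal U$. By \eqref{pend} and \eqref{pump}, $\tilde\phi_0$ is, up to $o(1)$, the same affine function of time for all these solutions, with slope $\alpha_*+o(1)$. By \eqref{energy} and dominated convergence, the turn changes $E$ by
\[
\frac{G_0}6\big(\mathsf M(\tilde\phi_0(t_*))+o(1)\big).
\]

Let $\bar t=t+\tau-\tau_1/4+O(1)$ be a time at which this affine function is a zero of $\mathsf M$. Take a subinterval on which $t_*$ ranges from $\bar t-1$ to $\bar t+1$. The solutions at its end points return with energies of order $G_0$ and of opposite signs. They stay at a distance at least $\sqrt{G_0}$ from the saddle, where the perturbation $h^{-4}G_0$ is negligible. So they leave $\mathcal U$ through opposite faces within a time $O(|\log\eta|)$.

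Between them lies an interval whose solutions stay in $\mathcal U$ until $\bar t+\tau_1/2$, and whose end points are on opposite faces at that time. These solutions return with $E=o(G_0)$, so they have $t_*=\bar t+o(1)$. We set $t'=\bar t+\tau_1/4$.

\emph{The cone condition.} Suppose that two of these solutions violate \eqref{cone} at time $t'$, for arbitrarily large $\xi$. Put $\varrho=|\Delta P(\bar t)|$. They satisfy \eqref{cone} from $t$ until the turn, and they violate it from their return to $\mathcal U$ until $t'$. Hence \eqref{pend} gives, for $t''\in[t,t']$,
\[
|\Delta P(t'')|\le C\varrho\big(e^{-|t''-\bar t|/2}+\eps^{1/10}\big),\qquad|\Delta|_c\le C\eps^{1/10}\varrho,\qquad\Delta\tilde\phi_0=o(\varrho).
\]
Along a subsequence, $\Delta P/\varrho$ converges to a nonzero decaying solution of the variational equation along the separatrix. This is a multiple of $(\kappa_*',\kappa_*'')$. We take the difference of the two equations \eqref{energy} and integrate by parts. We find that $(\Delta E(t')-\Delta E(t))/(G_0\varrho)$ converges to a nonzero multiple of $\alpha_*\mathsf M'$, evaluated at a zero of $\mathsf M$. This limit is not zero.

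On the other hand $|P|\le Ch^{-4}G_0$ at times $t$ and $t'$. At these times, therefore, $|\Delta E|\le Ch^{-4}\eps^{1/10}G_0\varrho$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{transfer}}
\emph{The start.} The periodic solution belongs to our family and stays in $\mathcal U$. Any two members of the family satisfy \eqref{cone} at time $-T_1$. We compare a member with the periodic solution, as long as it is controlled and in $\mathcal U$. The quantity
\[
\mathsf d=\eps^{-1/5}|\Delta(\mu,\sigma,I^\perp)|+|\Delta\vartheta|+\|\Delta z\|
\]
satisfies $\mathsf d'\le\mathsf d/10+\eta^{1-}|\Delta y_+|$. Indeed, the other coordinates enter the equations of these variables only through terms of size $\eta^{1-}$. Since $|\Delta y_+|'\ge|\Delta y_+|/2$, we get $\mathsf d\le\eta^{1-}$.

So up to time $\tau_1$ the solutions remain controlled until they leave $\mathcal U$. By connectedness some interval is ready at time $0$. Its solutions have the required behaviour for $t\le0$. At $t=0$ they satisfy $\En\le\eta^{2-}$, and $\|z\|,|\mu_0|,|I^\perp|\le\eta^{1-}$.

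We now apply Lemma \ref{turn} repeatedly, until time $T$ is passed. We have to choose the waiting times so that \eqref{better} persists.

\emph{The variables $z$, $I^\perp$ and $\mu_0$.} The bound on $z$ is given by Lemma \ref{empty}, and $I^\perp=O(\eta^{1/2})$ by \eqref{pump}. Also $K$ is conserved up to $O(\eta^{1/2})$. When the interval is ready we have $P=O(\eta^{1-})$, and hence $|I-I^*|\le C(|\mu_0|+h^{100})$. We expand $K$ at $I^*$. Since $\Omega$ is orthogonal to all the triples except the clock, we get $\lambda|\mu_0|\le C(\mu_0^2+h^{200})$. As $|\mu_0|\le h^{50}$, this gives $|\mu_0|\le Ch^{98}$.

\emph{The derivative of $\En$.} The function $\En$ commutes with $K_p$ and $K_c$. It also commutes with $K_l$, because $\nabla F(I^*(\omega))$ is orthogonal to all the locks. Write $\dot I^*=\frac d{dt}I^*(\omega(t))$. By Taylor's formula and Theorem \ref{normal}.iii--iv,
\[
\big|\partial_t\En+\dot I^*\cdot\nabla_I\En\big|\le C_0\frac{|\dot\omega|}\omega\,\En .
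\]
The constant is numerical because $|\dot I_n^*|/I_n\le2|\dot\omega|/\omega$ on the chain, while $|\dot I_n^*|\le C_0L^2|\dot\omega|\le C_0h^{100}|\dot\omega|/\omega$ on the heavy sites.

Moreover $\vl_i\cdot\nabla_I\En=\dot\vartheta_i+O(\eta^{1.1-})$, $|\dot\sigma^*|\le L^*/T$, $|\ddot\sigma^*|\le L^*/T^2$ and $\dot\mu_m^*=o(G_2)$. Set
\[
e_m=\vb_m\cdot\nabla_I\En\quad(m=1,2),\qquad\mathsf f=(\partial\En/\partial\theta_{x_8},\ \partial\En/\partial\theta_{x_9}).
\]
Using \eqref{pump} we obtain
\begin{equation}\label{lyap}
\frac d{dt}(\En+\dot\sigma^*\cdot\vartheta)\le C_0\frac{|\dot\omega|}\omega\En+\mathcal R+\eta^{2.2-},
\end{equation}
where
\[
\mathcal R=\sum_{m=1}^2G_m(\sin\phi_m+o(1))\,e_m+C\xi G_1|\mathsf f| .
\]

The terms of $K_l$ which join $\Lambda_{4,5}$ to $\Lambda_{6,7}$ are $O(\eta^{1-})$. Hence $\dot e=-\mathsf A\mathsf f+O(\eta^{1.1-})$, with a $2\times2$ matrix $\mathsf A=w_0+o(1)$, and both $\mathsf f$ and $\mathsf A\mathsf f$ have derivative $O(\eta^{1.4})$. So for a time $3\tau_2$ after a ready time $t$, the vector $e$ equals an affine function of time up to $O(\eta^{1.1-})$. This function is known at time $t$, and it does not depend on the solution or on the later turns. Let $\hat e_m$ be the maximum modulus of its $m$-th component on $[t,t+2\tau_2]$. Then
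\[
|\mathsf f|\le C(\hat e_1+\hat e_2)/\tau_2+\eta^{1.1-}.
\]

\emph{The choice of the turns.} By \eqref{pend}, the angles $\tilde\phi_1,\tilde\phi_2$ vary by $o(1)$ during a time $3\tau_2$ with a bounded number of turns. By \eqref{jump}, each turn adds $\pi/3$ to $\phi_1$ and $-2\pi/3$ to $\phi_2$. For real $a_1,a_2$ the function
\[
j\mapsto a_1\sin(\phi_1+j\pi/3)+a_2\sin(\phi_2-2j\pi/3)
\]
has mean zero and mean square $(a_1^2+a_2^2)/2$ on $\Z/6\Z$. Its minimum is therefore at most $-(|a_1|+|a_2|)/C_0$.

We organize the applications of Lemma \ref{turn} in cycles made of two halves. In each half we make at most five steps with $\tau=\tau_1$, and then one step with $\tau=\tau_2$. The short steps serve to reach the minimizing $j$, where $a_m$ is $G_m$ times the mean of the affine approximation of $e_m$ on $[t,t+\tau_2]$ in the first half, and on $[t+\tau_2,t+2\tau_2]$ in the second. The two means of an affine function control its maximum. So over a cycle
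\[
\int\mathcal R\,dt\le-\frac{\tau_2}{C_0}(G_1\hat e_1+G_2\hat e_2)+C\tau_1G_1(\hat e_1+\hat e_2)+\eta^{2.2-}\le\eta^{2.2-},
\]
because $\tau_1G_1=o(\tau_2G_2)$.

Over a part of a cycle the integral is $O(\eta^{1.6})$, and $|\dot\sigma^*\cdot\vartheta|\le\eta^{1.11-}$. Gronwall's inequality applied to \eqref{lyap} gives
\[
\En\le(\omega_0/\omega_1)^{C_0}\big(\eta^{1.11-}+T\eta^{2.2-}\big)\le\eta^{1.09-}.
\]
Thus \eqref{better} holds at every step, and Theorem \ref{transfer} is proved.\qed

\section{Existence of solutions with unbounded moments}\label{S7}

\begin{theorem}\label{approx}
Let $v$ be a solution of \eqref{ham} which issues from a regular orbit $U$, and let $t_0\in\mathbb R$ and $N\ge1$. Then there are a solution $v^+$, issuing from a regular orbit $U^+$, and a time $t^+$ such that
\[
\|v^+(t^+)-v(t_0)\|_N\le1/N,\qquad\mathcal M_{1+1/N}(\mathcal JU^+(0))>N .
\]
\end{theorem}

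\begin{proof}
We take $U^+$ from Theorem \ref{periodic}, with $\xi$ large. Choose $t_1=O(\xi^3)$ such that $T/h+t_1\in4T_0\N$ and $\|v-U\|\le h^{1/2}\delta_1^2$ for $t\le-t_1$. The function
\[
\tilde v(t)=h^{-1/2}v\big((t-T)/h-t_1\big)
\]
solves the rescaled equation, and for $t\le T$ it is within $\delta_1^2$ of the rescaled $U$.

Consider the solution of Theorem \ref{transfer}. We integrate the equation of $X^c$ forwards from $-T$, and that of $X^u$ backwards from $2T$. Since the coupling is bounded by $\delta^2$, this gives $\|X-U\|\le\delta^{3/2}$ on $[-T,2T]$.

Now we change $X^u(-T_1)$ so that $X$ and $\tilde v$ have the same unstable component at time $T$. By \eqref{oldcone}, this changes the solution by at most $\delta_1e^{t-T}$ for $t\le T$. The same integration, applied to $X-\tilde v$, gives
\[
\|X-\tilde v\|\le\delta^{3/2}\qquad\mbox{on }[-T,T].
\]

The truncation does not act on this solution for $t\le T$. For $t\le-T$ this follows from its closeness to $(X^+,Y^+)$. On $[-T,T]$ we have $\|X-U\|\le\delta_1$, and $X$ is $o(\delta)$ on $\partial B$ by the exponential decay of $v$. Moreover \eqref{tail} and Gronwall's inequality give $\|\varphi Y\|\le e^{3\xi^2}$, so $Y$ is $o(\delta)$ on $\partial B$ too.

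Going back to the original units, we have found a solution $c$ of \eqref{ham} such that
\begin{gather}
\|c(t)-U^+(t)\|\le e^{2\xi^3+h\lambda t/2}\qquad(-T_1/h\le t\le0),\label{past}\\
\|c(T/h)-v(-t_1)-h^{1/2}Y(T)\|\le\delta .\label{final}
\end{gather}
At time $T$ the actions of the chain are $O(\omega_1)$. By Theorem \ref{normal}.i,
\[
\|Y(T)\|_N^2\le C\big(\xi^{12N}+\omega_1L(Ld)^{2N}+L^*\eta\big)\le C\xi^{12N}.
\]
We keep $\xi$ fixed and let $T_1\to\infty$. By the Arzel\`a-Ascoli theorem, applied to each component in \eqref{eq}, a subsequence converges to a solution $v^+$. The three estimates pass to the limit. By \eqref{past}, $v^+$ issues from $U^+$.

Let $t^+=T/h+t_1+t_0$. Let $\tilde Y$ be the solution of \eqref{ham} with initial datum $h^{1/2}Y(T)$, which is supported in $B$. During the time $t_1+t_0=O(\xi^3)$, the solution $\tilde Y$ is $O(\delta)$ to the left of $\xi^6/4$, and $v$ is $O(\delta)$ to the right of that point. So their sum solves the equation up to $O(\delta)$. By \eqref{final} and Gronwall's inequality,
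\[
\|v^+(t^+)-v(t_0)-\tilde Y(t_1+t_0)\|\le e^{C\xi^3}\delta .
\]

This difference is also $o(1)$ in the norm $\|\cdot\|_N$. Indeed, for $n\ge\eta^{-10}$ each of the three sequences has $\ell^2$ norm at most $e^{-\sqrt n}$ on $|j|\ge n$. For $v^+$ this follows from \eqref{speed} over a time $n/4$, from \eqref{past}, and from \eqref{decay} applied to $U^+$. Finally, \eqref{speed} gives $\|\tilde Y(t_1+t_0)\|_N\le Ch^{1/2}\xi^{9N}=o(1)$.
\end{proof}

\begin{theorem}\label{main}
Assume Hyp.1. Every neighbourhood of zero in $\mathcal S$ contains an initial datum such that the solution of \eqref{eq} satisfies
\[
\limsup_{t\to+\infty}\ \sum_{n\in\Z}|n|^p|u_n(t)|^2=+\infty\qquad\mbox{for every }p>1 .
\]
\end{theorem}

\begin{proof}
Let $\mathcal A$ be the closure in $\mathcal S$ of the set of the values $\mathcal Jv(t_0)$, where $v$ issues from a regular orbit and $t_0\in\mathbb R$. It is a complete metric space, and it contains $0$. Let $\mathcal O_N\subset\mathcal A$ be the set of initial data for which $\mathcal M_{1+1/N}(u(t))>N$ at some negative time. This set is open.

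It is also dense. Indeed, apply Theorem \ref{approx} with an arbitrarily large $N'\ge N$. The solution $v^+$ tends to $U^+(0)$ in $\ell^2$ along a sequence of times going to $-\infty$. The moments are lower semicontinuous and increase with $p$, so $\mathcal Jv^+(t^+)\in\mathcal O_N$.

By Baire's theorem $\bigcap_N\mathcal O_N$ is dense in $\mathcal A$. For its elements every moment of order $p>1$ is unbounded on $t\le0$. By \eqref{speed} the moments are bounded on bounded intervals of time. Complex conjugation reverses time and gives the statement.
\end{proof}

\begin{remark}
The restriction $p>1$ comes from the conservation of the centre of mass. The heavy sites have to compensate the first moment of the chain, and this is why $L^2\omega_0$ must be small. The cases of moments of order $p\le1$ and of a weak field are left open.
\end{remark}

\appendix

\section{Proof of Lemma \ref{floquet}}

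The operator $\mathcal T$ is real-linear and symplectic; spectral notions refer to its complexification. By Duhamel's formula, $\mathcal T-i$ maps $\ell^2$ boundedly into a space with an exponential weight. Hence the singular values of $\mathcal T^2+1$ decay exponentially. By Weyl's inequality so do its eigenvalues.

For a trace class operator $A$ with singular values $s_n$ one has \cite[Chapter V, \S5]{GK}
\[
\|(1-A)^{-1}\|\le|\det(1-A)|^{-1}\prod_n(1+s_n).
\]
We apply this to $A=(\mathcal T^2+1)/(\zeta^2+1)$, where $|\zeta|\le2$ and $\zeta^2$ is at distance at least $\rho\in(0,1/2)$ from the spectrum of $\mathcal T^2$. In the product and in the determinant, all but $O(|\log\rho|)$ factors are geometrically close to $1$. Each of the others costs at most $C/\rho$. Therefore
\begin{equation}\label{resolvent}
\|(\mathcal T-\zeta)^{-1}\|\le e^{C\log^2\rho}.
\end{equation}

i. The quadratic form $\operatorname{Im}\langle v,\mathcal Tv\rangle$ is invariant under $\mathcal T$. So it vanishes on the real span of the generalized eigenspaces with eigenvalues of modulus larger than $1$. It is a compact perturbation of $\pm\|v\|^2$, hence this span has finite dimension. The bound on $\mathcal T^n$ follows from \eqref{resolvent} and Cauchy's formula on the circle $|\zeta|=1+1/M$.

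ii. The shift $v\mapsto iv(\cdot+T_0)$ acts on $\mathcal X_{MT_0}$ with the reversibility condition omitted. It commutes with the linearized operator, and its $M$-th power is the identity. The average over its powers projects $\mathcal X_{MT_0}$ onto $\mathcal X_{T_0}$, where the operator is invertible. On the kernel of this projection the inverse is bounded by
\[
CM\max\{\|(\mathcal T-\zeta)^{-1}\|:\ \zeta^M=1,\ \zeta\ne1\},
\]
and it preserves reversibility by uniqueness. Since $M$ is odd, by \eqref{resolvent} it suffices that no eigenvalue $\mu$ of $\mathcal T^2$ be within $M_0^{-3}$ of an $M$-th root of unity other than $1$.

Each $\mu$ is that close to at most one root of unity of order at most $2M_0$. If this root has odd order $r>1$, then $r\ge1/(C_0|\mu+1|)$, and we have to exclude the multiples of $r$. Only $O(\log M_0)$ eigenvalues are concerned. Take $a=n!$. If $r\le n$, no $M\equiv1\pmod a$ is excluded. Otherwise the excluded proportion is at most $1/r+C/M_0$. In total it is at most
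\[
\sum_\mu\min(1/n,\,C_0|\mu+1|)+C\,\frac{\log M_0}{M_0},
\]
which is less than $1/4$ if $n$ and then $M_0$ are large.\qed

\end{document}
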